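# The long-range random-cluster model: continuity for $q<2$ and discontinuity for $q>2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In high dimensions, the random-cluster model with cluster weight $q$ is conjectured to have a continuous phase transition when $q\le 2$ and a discontinuous one when $q>2$. We prove this for every real $q>1$ other than the Ising value $q=2$, for long-range models on $\mathbb Z^d$. The kernel decays like $\|x\|^{-d-\alpha}$ with $d\ge100\alpha$, and either the kernel is sufficiently spread out or $\alpha$ is sufficiently small. For $1<q<2$ we also compute the critical exponents:
$$\phi_{\beta_c}(|K|\ge n)\asymp n^{-1/2},\qquad \phi_{\beta_c-t}|K|^p\asymp_p t^{1-2p},\qquad \phi_{\beta_c+t}(|K|=\infty)\asymp t.$$
The proof adapts Hutchcroft's real-space renormalization group for long-range percolation to a model with no BK inequality.

## 1 Introduction

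**The order of the random-cluster phase transition.** The random-cluster model is obtained from Bernoulli percolation by giving each cluster a weight $q\ge1$. It encodes the Ising model when $q=2$ and the Potts models when $q=3,4,\ldots$. A central prediction is that the order of its phase transition changes at a critical value of $q$, equal to $4$ in the plane and to $2$ in high dimensions [14, Section 6.4]. *For $q<2$*, the high-dimensional model should have a continuous transition with the **mean-field** exponents of percolation. *For $q>2$*, the density of the infinite cluster should jump at the critical point.

The planar prediction is proved in [8, 12], and the threshold $q=2$ is established on the complete graph [6] and on trees [15]. For non-planar models on $\mathbb Z^d$, discontinuity is known for large $q$ [21], and for integer $q\ge3$ with suitable spread-out interactions [5, 13]. Continuity is known in many settings when $q=2$ [2, 3] and when $q=1$ [4, 16, 17], and has recently been announced for percolation on $\mathbb Z^3$ [24]. To our knowledge, it has not been proved for any $q\in(1,2)$ in any non-planar model on $\mathbb Z^d$. The usual routes to mean-field behaviour, including the lace expansion [16, 17] and the recent method of [10], rely on inequalities of BK or Simon–Lieb type that are not available for these values of $q$.

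The goal of this paper is to prove the high-dimensional prediction for a class of *long-range* models. We use the real-space renormalization group (RG) that Hutchcroft developed for long-range percolation [19, 20]. Our results require a small parameter, and they do not cover finite-range models.

### 1.1 The model and the main results

Let $d\ge1$ and $q>1$, and let $J:\mathbb Z^d\to[0,\infty)$ be symmetric with $J(0)=0$ and $\sum_xJ(x)=1$. For finite $\Lambda\subset\mathbb Z^d$ and $\beta\ge0$, the **free** measure $\phi^0_{\Lambda,\beta}$ gives each set $\omega$ of pairs in $\Lambda$ a probability proportional to
$$q^{\#\text{clusters of }\omega}\prod_{\{x,y\}\in\omega}\bigl(e^{q\beta J(y-x)}-1\bigr).$$
The factor $q$ in the exponent only rescales $\beta$. The **wired** measure $\phi^1_{\Lambda,\beta}$ is defined in the same way after contracting $\mathbb Z^d\setminus\Lambda$ to a single vertex $\partial$. These measures have monotone limits $\phi^0_\beta$ and $\phi^1_\beta$ as $\Lambda\uparrow\mathbb Z^d$.

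We write $K_x$ for the cluster of $x$, put $K=K_0$, and define
$$\theta(\beta)=\phi^1_\beta(|K|=\infty),\qquad \beta_c=\inf\{\beta:\theta(\beta)>0\}.$$
The transition is **continuous** if $\theta(\beta_c)=0$. We use three standard facts [1, 14]:

- $\phi^1_{\Lambda,\beta}(0\leftrightarrow\partial)$ decreases to $\theta(\beta)$, so that $\theta$ is right-continuous.
- $\phi^0_\beta=\phi^1_\beta$ whenever $\theta(\beta)=0$.
- $\beta_c\ge1/q$, by comparison with Bernoulli percolation.

Our hypothesis on the kernel is that, for a small $\varepsilon>0$,
$$\sum_x\min\{J(x),\varepsilon s^{100}\}\ge s\qquad\text{for every }0<s\le1.\tag{$*$}$$

**Asymptotic notation.** The relations $\preceq$, $\succeq$, $\asymp$ and $O(\cdot)$ hide positive constants depending only on $q$ and on any parameter shown as a subscript. In particular, they do not depend on $\varepsilon$. We use the same symbol for a measure and its expectation.

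**Main results.** Our first theorem treats the range between percolation and the Ising model.

**Theorem 1.1** (Continuity and mean-field exponents). *For each $1<q<2$ there exists $\varepsilon>0$ such that if $J$ satisfies $(*)$, then $\beta_c<\infty$ and $\theta(\beta_c)=0$. Moreover,*
$$\phi^1_{\beta_c}(|K|\ge n)\asymp n^{-1/2},\qquad \phi^1_{\beta_c-t}|K|^p\asymp_p t^{1-2p},\qquad \theta(\beta_c+t)\asymp t$$
*for all integers $n,p\ge1$ and all $0<t\le\beta_c$.*

Our second theorem shows that the threshold $q=2$ is sharp.

**Theorem 1.2** (Discontinuity). *For each real $q>2$ there exists $\varepsilon>0$ such that if $J$ satisfies $(*)$, then $\beta_c<\infty$, $\theta(\beta_c)>0$, and $\sup_{\beta<\beta_c}\phi^1_\beta|K|<\infty$.*

**Corollary 1.3** (Power-law kernels). *Fix $d\ge1$, a norm $\|\cdot\|$, and $q\in(1,\infty)\setminus\{2\}$. Let $J(x)$ be proportional to $\max\{L,\|x\|\}^{-d-\alpha}$ for $x\ne0$, where $L\ge1$ and $0<\alpha\le d/100$. If $\alpha L^{-d}$ is sufficiently small, then the conclusions of Theorem 1.1 hold when $q<2$ and those of Theorem 1.2 hold when $q>2$.*

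*Proof of Corollary 1.3.* In this proof constants depend on $d$ and the norm. We have $\sum_{\|x\|\ge r}\|x\|^{-d-\alpha}\asymp r^{-\alpha}/\alpha$ for $r\ge1$. Hence $J(x)=v\min\{1,L/\|x\|\}^{d+\alpha}$ with $v\asymp\alpha L^{-d}$, and $\sum_{\|x\|\ge r}J(x)\ge c(L/r)^\alpha$ for $r\ge L$. It follows that
$$\sum_x\min\{J(x),u\}\ge c(u/v)^{\alpha/(d+\alpha)}\ge c(u/v)^{1/100}$$
for $u\le v$. The sum equals $1$ for $u\ge v$, so $(*)$ holds for every $\varepsilon\ge c^{-100}v$. ∎

**Remark 1.4.** Taking $L=1$ and $\alpha$ small gives pure power laws in every dimension. With the $\ell^1$ norm, this is a family for which Biskup, Chayes and Crawford [5] found a jump for integer $q\ge3$. Taking $d>200$ allows $\alpha>2$, so that kernels of finite variance are also covered. We have not optimized the constant $100$, and expect the condition $d>3\alpha$ to suffice.

### 1.2 The RG framework and the effective potential

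As in [19, 20], we cut off the kernel by subtracting a constant. Let $J_k=\max\{J-u_k,0\}$, where $u_k$ is the smallest number with $\sum_xJ_k(x)=1-2^{-k}$. Each $J_k$ has finite support, $J_0=0$, and $(*)$ gives
$$0\le J_j-J_k\le u_k\le\varepsilon2^{-100k}\qquad\text{for }j>k.\tag{1.1}$$

Let $W(x)=e^{(q-1)x}+(q-1)e^{-x}$. Given couplings $A_e\ge0$ on a finite graph and an **external field** $h\ge0$, define
$$Z_{A,h}=\sum_\omega\prod_{e\in\omega}(e^{qA_e}-1)\prod_{\text{clusters }C}W(h|C|),$$
and let $\phi_{A,h}$ be the associated probability measure. Since $W(0)=q$, this is the random-cluster measure when $h=0$.

We work mostly on the torus $(\mathbb Z/N\mathbb Z)^d$. We always take $N$ large enough that the cut-off kernels under discussion are supported in $(-N/2,N/2)^d$. All estimates are uniform in $N$, which we omit from the notation. Write $\phi_{k,\beta,h}$ for the torus measure with couplings $\beta J_k$, and put $\phi_{k,\beta}=\phi_{k,\beta,0}$. The **pressure**, **magnetization**, **effective potential** and **inverse susceptibility** are
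$$F_k(\beta,h)=\frac1{(q-1)N^d}\log\frac{Z_{\beta J_k,h}}{Z_{\beta J_k,0}},\qquad M_k=\partial_hF_k,$$
$$\Psi_k(\beta,m)=\sup_{h\ge0}\,[hm-F_k(\beta,h)]\quad(0\le m\le1),\qquad a_k(\beta)=\frac1{\phi_{k,\beta}|K|}.$$
We often suppress $\beta$.

### 1.3 About the proof

The idea we take from [19, 20] is that the derivative in the cut-off consists of a mean-field term and an error. The error is controlled by the event that the two ends of a new edge already lie in one cluster, and the *hydrodynamic condition* of those papers makes it negligible. For percolation this yields a hierarchy of equations for the moments of $|K|$, whose errors are bounded with the help of the BK and tree-graph inequalities.

For $q>1$ those inequalities are missing. We instead follow the whole effective potential, which distinguishes $q<2$ from $q>2$. There are three steps.

1. In Section 3 we bound the error in the flow of the pressure by a small multiple of $\partial_h^2F$. It follows that one RG step subtracts a quadratic from $\Psi_k$ and takes a convex hull, up to a very small *additive* error. This needs no a priori control of the clusters.
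2. The additive error says nothing about $m$ very close to $0$, where a weak first-order transition could occur. In Section 4 we use the OSSS inequality to show that a small magnetization at one small positive field implies moment bounds at a slightly smaller $\beta$. These give a Taylor expansion of $\Psi_{k+1}$, which lets us remove the additive error.
3. When $q<2$, the initial potential satisfies $\Psi_0(m)\ge\frac12m^2+\frac{2-q}6m^3$ on all of $[0,1]$. In Section 5 we show that a bound of this form survives every RG step. Section 6 applies the same tools to $q>2$.

## 2 The random-cluster model in an external field

In this section we collect the basic properties of $\phi_{A,h}$ and explain how estimates on the torus transfer to $\mathbb Z^d$. Sections 2–4 apply to every $q>1$.

### 2.1 Monotonicity and derivative formulae

Define
$$f(x)=\frac{W'(x)}{(q-1)W(x)}=\frac{e^{qx}-1}{e^{qx}+q-1},\qquad\text{so that}\qquad f'=(1-f)\bigl(1+(q-1)f\bigr).$$
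For $x\ge0$ we have
$$\tfrac12\min\{x,1\}\le f(x)\le qx,\qquad f(x)=x+\tfrac{q-2}2x^2\pm O(x^3).\tag{2.1}$$
A direct calculation gives $qW(x+y)=W(x)W(y)[1+(q-1)f(x)f(y)]$. Write $f_x=f(h|K_x|)$. Opening an edge $e=\{x,y\}$ therefore multiplies the product of the cluster weights by $\rho_e/q$, where
$$\rho_e=1+(q-1)\bigl[\mathbb 1(x\leftrightarrow y)+f_xf_y\mathbb 1(x\nleftrightarrow y)\bigr]\in[1,q].$$

Given the other edges, the odds that $e$ is open are $(e^{qA_e}-1)\rho_e(\omega\setminus e)/q$. These odds increase with $\omega$, $A$ and $h$. By [14, Chapter 2], the measure $\phi=\phi_{A,h}$ is monotonic, satisfies the FKG inequality, and is stochastically increasing in $A$ and $h$. The same holds after forcing some edges to be closed or open, which amounts to setting their couplings to $0$ or $\infty$.

Differentiating the weights gives $\partial_{A_e}(Z\,\phi[g])=Z\,\phi[\rho_e\,g(\omega\cup e)]$ for any function $g$ of $\omega$. The measure with $e$ forced open is $\phi^e[g]=\phi[\rho_e\,g(\omega\cup e)]/\phi[\rho_e]$. Thus
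$$\partial_{A_e}\log Z=\phi[\rho_e]=\frac{q\,\phi(e\text{ open})}{1-e^{-qA_e}},\tag{2.2}$$
$$\partial_{A_e}\phi[g]=\phi\bigl[\rho_e\,(g(\omega\cup e)-g(\omega))\bigr]+\operatorname{Cov}(\rho_e,g)=\phi[\rho_e]\bigl(\phi^e[g]-\phi[g]\bigr).\tag{2.3}$$
Similarly,
$$\partial_h\log Z=(q-1)\sum_x\phi[f_x],\qquad \partial_h\phi[g]=(q-1)\sum_x\operatorname{Cov}(g,f_x).\tag{2.4}$$

In particular, $M_k=\phi_{k,\beta,h}[f_0]$ lies in $[0,1)$ and increases with $\beta$ and $h$. Hence $F_k$ is convex in $h$, $\Psi_k\ge0$, and $F_k(h)=\max_{0\le m\le1}[hm-\Psi_k(m)]$. By (2.2) we also have $|\partial_\beta F_k|\le1/2$. Since $M_0=f$, the initial potential is determined by
$$\Psi_0(0)=\Psi_0'(0)=0,\qquad \Psi_0''(m)=\frac1{(1-m)(1+(q-1)m)}.\tag{2.5}$$

The next inequality is used throughout [20] for $q=1$. It needs only monotonicity.

**Lemma 2.1.** *If $g_1$ and $g_2$ are non-negative increasing functions of a vertex set, then*
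$$0\le\operatorname{Cov}\bigl(g_1(K_x),g_2(K_y)\bigr)\le\phi\bigl[g_1(K_x)g_2(K_y)\mathbb 1(x\leftrightarrow y)\bigr].$$

*Proof of Lemma 2.1.* The lower bound is FKG. Given $K_x=U$ with $y\notin U$, the configuration off $U$ has the law obtained by setting all couplings touching $U$ to zero. This law is dominated by $\phi$. Thus $\phi[g_1(K_x)g_2(K_y)\mathbb 1(x\nleftrightarrow y)]\le\phi[g_1(K_x)]\,\phi[g_2(K_y)]$, which is the upper bound. ∎

### 2.2 From the torus to $\mathbb Z^d$

**Lemma 2.2.** *Let $\beta\ge0$, let $n,p\ge1$, and let $N\to\infty$ along any sequence. Then:*

1. $\phi^1_\beta[|K|\wedge n]\preceq n^2\limsup_k\limsup_NF_k(\beta,1/n)$.
2. $\limsup_N\phi_{k,\beta}[|K|\wedge n]\le\phi^1_\beta[|K|\wedge n]$ *for every $k$.*
3. $\phi^0_\beta|K|^p\le\sup_k\limsup_N\phi_{k,\beta}|K|^p$.
4. $\lim_{h\downarrow0}\sup_k\limsup_NM_k(\beta,h)\le\theta(\beta)$.

*Proof of Lemma 2.2.* Let $\Lambda$ be a box of side $N$, and let $Z_h$ be the partition function on $\Lambda\cup\{\partial\}$ with couplings $\beta J$. We have $\log(W(x)/q)=(q-1)\int_0^xf\succeq x\min\{x,1\}$, so Jensen's inequality gives
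$$\log\frac{Z_{1/n}}{Z_0}\succeq n^{-2}\sum_{x\in\Lambda}\phi^1_{\Lambda,\beta}[|K_x|\wedge n]\ge n^{-2}N^d\bigl(\phi^1_\beta[|K|\wedge n]-o(1)\bigr).$$
The last step uses that $\phi^1_{\Lambda,\beta}$ dominates $\phi^1_\beta$ inside $\Lambda$. These couplings differ in $\ell^1$ from those of the torus with kernel $\beta J_k$, together with an isolated vertex, by at most $\beta2^{-k}N^d+o(N^d)$. Item 1 now follows from (2.2).

Inside a fixed box, the torus measure lies stochastically between the free and wired measures for $J_k$ once $N$ is large. This gives item 3 by monotone convergence. It gives item 2 because $|K|\wedge n$, computed using only edges in the support of $J_k$, is a local increasing function.

For item 4, fix a box $\Lambda\ni0$. Consider the measure on $\Lambda\cup\{\partial\}$ with couplings $\beta J$ and field $h$ in which $\partial$ has infinite size. By this we mean that the cluster $C$ of $\partial$ has weight $e^{(q-1)h|C\cap\Lambda|}$, and that $f_x=1$ on it. The formula for the conditional odds is unchanged. Hence, for large $N$, this measure dominates the image of $\phi_{k,\beta,h}$ under contraction of the complement of $\Lambda$. So $M_k(\beta,h)$ is at most $f(h|\Lambda|)$ plus the probability of $0\leftrightarrow\partial$ under this measure. This bound does not depend on $k$ and tends to $\phi^1_{\Lambda,\beta}(0\leftrightarrow\partial)$ as $h\downarrow0$. Finally let $\Lambda\uparrow\mathbb Z^d$. ∎

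## 3 The hydrodynamic estimate

The goal of this section is to show that the pressure follows the mean-field flow up to an additive error of size
$$\delta_k=\varepsilon^{1/2}2^{-84k}.$$
From now on we assume $(*)$ with $\varepsilon$ sufficiently small.

### 3.1 A variational formula for one RG step

Given $k<j$ and $0\le\beta\le2$, put $\sigma=\beta(2^{-k}-2^{-j})$ and
$$\hat F(h)=\max_{m\ge0}\Bigl[F_k(h+\sigma m)-\tfrac12\sigma m^2\Bigr]=\max_{0\le m\le1}\Bigl[hm-\Psi_k(m)+\tfrac12\sigma m^2\Bigr].\tag{3.1}$$
The two expressions agree, as one sees by writing $F_k$ in terms of $\Psi_k$ and exchanging the maxima.

The following lemma is a quantitative form of the Lebowitz–Penrose formula [22]. Its proof uses the Hamilton–Jacobi point of view on mean-field models, for which see [7].

**Lemma 3.1.** *We have $|F_j(h)-\hat F(h)+\hat F(0)|\le\delta_k$ for every $h\ge0$.*

*Proof of Lemma 3.1.* Let $\Delta=(J_j-J_k)/(2^{-k}-2^{-j})$, which has total mass $1$. Let $\nu=\|\Delta\|_\infty/\min\{1,q-1\}$, so that $\nu\preceq\varepsilon2^{-99k}$ by (1.1). For $0\le s\le\sigma$ define
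$$\Phi(s,h)=\frac1{(q-1)N^d}\log\frac{Z_{\beta J_k+s\Delta,h}}{Z_{\beta J_k,0}}-\frac s{2(q-1)},\qquad M=\partial_h\Phi.$$
Then $\Phi(0,h)=F_k(h)$ and $\Phi(\sigma,h)-\Phi(\sigma,0)=F_j(h)$. It therefore suffices to prove that $\hat F\le\Phi(\sigma,\cdot)\le\hat F+\delta_k$.

By (2.2) and translation invariance,
$$\partial_s\Phi=\tfrac12M^2+\tfrac12\sum_y\Delta(y)T(y),\qquad T(y)=\operatorname{Cov}(f_0,f_y)+\phi\bigl[(1-f_0^2)\mathbb 1(0\leftrightarrow y)\bigr].$$
Both terms in $T(y)$ are non-negative. By (2.4) and the bound $f'\ge\min\{1,q-1\}(1-f^2)$,
$$\partial_hM=\phi\bigl[|K|f'(h|K|)\bigr]+(q-1)\sum_y\operatorname{Cov}(f_0,f_y)\ge\min\{1,q-1\}\sum_yT(y).$$
Consequently
$$0\le\partial_s\Phi-\tfrac12M^2\le\tfrac12\nu\,\partial_hM.\tag{3.2}$$

For the lower bound, fix $m\ge0$. The derivative of $s\mapsto\Phi(s,h+(\sigma-s)m)$ is at least $\frac12M^2-mM\ge-\frac12m^2$. Integrating and maximizing over $m$ gives $\Phi(\sigma,h)\ge\hat F(h)$.

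For the upper bound, given $y\ge0$, solve $\xi'(s)=-M(s,\xi(s))$ backwards from $\xi(\sigma)=y$. Then
$$y\le\xi(0)\le y+\sigma,\qquad \frac{\partial\xi(0)}{\partial y}=\exp\int_0^\sigma\partial_hM(s,\xi(s))\,ds.$$
By the mean value theorem, there is $y\in[h,h+\nu]$ for which the last integral is at most $\log(1+\sigma/\nu)$. Fix this $y$, and let $m$ be the average of $M$ along the trajectory, so that $\xi(0)=y+\sigma m$.

By (3.2), the derivative of $\Phi(s,\xi(s))$ is at most $-\frac12M^2+\frac12\nu\,\partial_hM$. Jensen's inequality gives
$$\Phi(\sigma,h)\le\Phi(\sigma,y)\le F_k(y+\sigma m)-\tfrac12\sigma m^2+\tfrac12\nu\log(1+2/\nu).$$
Since $F_k$ is $1$-Lipschitz, the right side is at most $\hat F(h)+\nu+\frac12\nu\log(1+2/\nu)$. This error is $O(\nu^{9/10})=O(\varepsilon^{9/10}2^{-89k})$, which is at most $\delta_k$ for small $\varepsilon$. ∎

### 3.2 Persistence of order

We next show that order which appears at one scale survives at all later scales.

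**Lemma 3.2.** *Let $1/(2q)\le\beta\le2$ and $k<j$, and let $m$ minimize $\Psi_k(m)-\frac12\sigma m^2$ over $[0,1]$. There is $C=C(q)$ such that, for every $i>j$ and $h>0$,*
$$M_i(\beta,h)\ge\bigl(m^2-C2^j\delta_k\bigr)_+^{1/2}-\delta_{i-1}/h.$$

*Proof of Lemma 3.2.* Since $m$ is a minimizer, $\hat F(h)-\hat F(0)\ge hm$ for every $h$. Lemma 3.1 then gives $\Psi_j(m)\le\delta_k$.

Set $m_j=m$, and for $i\ge j$ let $m_{i+1}$ minimize $\Psi_i(m')-\beta2^{-i-2}(m')^2$. The same argument gives $\Psi_{i+1}(m_{i+1})\le\delta_i$. Comparing $m_{i+1}$ with $m_i$ and using $\Psi_i\ge0$, we obtain
$$m_{i+1}^2\ge m_i^2-\beta^{-1}2^{i+2}\Psi_i(m_i).$$
These losses sum to $O(2^j\delta_k)$. The claim follows because $hM_i(h)\ge F_i(h)\ge hm_i-\Psi_i(m_i)$. ∎

## 4 Regularity at small fields

In this section we prove the estimates that remove the additive error in Lemma 3.1. The cut-off $k$ is fixed and omitted from the notation. None of the constants depend on it.

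### 4.1 From truncated moments to moments

We use a consequence of the OSSS inequality for monotonic measures [11], proved by Hutchcroft [18, Proposition 3.1]. If $\mu$ is a monotonic measure on the edge configurations of a finite graph, then for every vertex $v$ and integer $n\ge1$,
$$\sum_e\operatorname{Cov}_\mu\bigl(\mathbb 1(|K_v|\ge n),\omega(e)\bigr)\ge\frac12\left[\frac{1-e^{-1}}{\max_u\mu[1-e^{-|K_u|/n}]}-1\right]\mu(|K_v|\ge n).$$

The $\beta$-derivative of $\phi_{\beta,h}(|K|\ge n)$ is the sum of these covariances with weights $qJ_k(e)/(1-e^{-q\beta J_k(e)})\ge1/\beta$. For $\beta\le2$ we therefore have
$$\partial_\beta\log\phi_{\beta,h}(|K|\ge n)\ge\frac n{8\phi_{\beta,h}[|K|\wedge n]}-\frac14.$$
Integrating and using monotonicity, we obtain for $0<\eta\le\beta\le2$ that
$$\phi_{\beta-\eta,h}(|K|\ge n)\le2\,\phi_{\beta,h}(|K|\ge n)\exp\left[-\frac{\eta n}{8\phi_{\beta,h}[|K|\wedge n]}\right].\tag{4.1}$$
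We now iterate this inequality in the manner of Menshikov [23].

**Lemma 4.1.** *There is a universal constant $C_0$ with the following property. Let $0<\eta\le\beta\le2$, $h\ge0$ and $X\ge1$. If $\phi_{\beta,h}[|K|\wedge n]\le X$ for some integer $n\ge C_0(X/\eta)^2$, then*
$$\phi_{\beta-\eta,h}|K|^p\preceq_pX(X/\eta)^{p-1}\qquad\text{for every integer }p\ge1.$$

*Proof of Lemma 4.1.* Put $n_i=2^in$, $\eta_i=2^{-i/2}\eta/10$ and $\beta^{(i)}=\beta-\sum_{l<i}\eta_l\ge\beta-\eta/2$. Let $X_i=\phi_{\beta^{(i)},h}[|K|\wedge n_i]$.

If $X_i\le2X$ and $C_0$ is large, then (4.1) gives
$$\phi_{\beta^{(i+1)},h}(|K|\ge n_i)\le2\exp\bigl(-\sqrt{C_0n_i}/160\bigr)\le n_i^{-2},$$
and hence $X_{i+1}\le X_i+1/n_i$. By induction, $X_i\le X+2/n\le2X$ for every $i$. Thus $\phi_{\beta-\eta/2,h}|K|\le2X$, which proves the case $p=1$.

Applying (4.1) once more, together with Markov's inequality, yields
$$\phi_{\beta-\eta,h}(|K|\ge l)\le\frac{4X}l\,e^{-\eta l/(32X)}\qquad\text{for every }l\ge1.$$
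Summing against $pl^{p-1}$ proves the remaining cases. ∎

### 4.2 Expansion in the field

**Lemma 4.2.** *Suppose that $\phi_{\beta,h_0}|K|^3\le R$, where $0<h_0\le1$. Then for $0\le h\le h_0$,*
$$M(h)=h\,\phi_\beta|K|+\tfrac{q-2}2h^2\,\phi_\beta|K|^2\pm O(Rh^3).\tag{4.2}$$
*Moreover, there are $c=c(q)>0$ and a number $w$ with $|w|\preceq R$ such that*
$$\Psi(m)=\tfrac12am^2+wm^3\pm O(R^2m^4)\qquad\text{for }0\le m\le c\min\{h_0,1/R\}.\tag{4.3}$$

*Proof of Lemma 4.2.* Fix $h\le h_0$ and let $g=f(h|K|)$, so that $M(h)=\phi_{\beta,h}[g]$. By (2.4), Lemma 2.1 and (2.1),
$$0\le\phi_{\beta,h}[g]-\phi_{\beta,0}[g]\le(q-1)\int_0^h\phi_{\beta,t}\bigl[g\,|K|\,f(t|K|)\bigr]\,dt\preceq Rh^3.$$
Expanding $\phi_{\beta,0}[g]$ by (2.1) proves (4.2).

Integrating gives $F(h)=h^2/(2a)-vh^3\pm O(Rh^4)$, where $|v|\preceq R$ and $a\le1$. If $c$ is small then $F(4m)\ge4m^2$. By convexity, the supremum defining $\Psi(m)$ may therefore be restricted to $h\le4m$. On this interval, writing $h=am+z$, we have
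$$hm-F(h)=\tfrac12am^2+va^3m^3-\frac{z^2}{2a}\pm O(Rm^2|z|+Rm^4).$$
Taking $z=0$ for the lower bound and maximizing over $z$ for the upper bound gives (4.3) with $w=va^3$. ∎

### 4.3 The $\beta$-derivative of the susceptibility

Each use of Lemma 4.1 lowers $\beta$, so we also need to control how $a$ depends on $\beta$. We do this with an increasing coupling built along an exploration, as in [9, 11].

**Lemma 4.3.** *If $0\le\beta<\beta'\le2$, then $|a'(\beta')-a'(\beta)|\preceq(\beta'-\beta)^{1/2}\,\phi_{\beta'}|K|^4$.*

*Proof of Lemma 4.3.* All measures in this proof have $h=0$. Write $s=\beta'-\beta$ and $\chi=1/a$.

*A bound under conditioning.* Let $\psi_\beta$ be obtained from $\phi_\beta$ by forcing some edges to be open and some to be closed. Apply the first identity in (2.3) to $g=\mathbb 1(x\leftrightarrow z)$. Each of the two terms is at most a constant times the probability that $e$ touches $K_x$. For the covariance term this follows from Lemma 2.1. Summing over $e$ and integrating gives
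$$\psi_{\beta'}(x\leftrightarrow z)-\psi_\beta(x\leftrightarrow z)\preceq s\,\psi_{\beta'}|K_x|.\tag{4.4}$$
By (2.2), it follows that every unforced edge $e'=\{x,z\}$ satisfies
$$\psi_{\beta'}(e'\text{ open})-\psi_\beta(e'\text{ open})\preceq s\,J_k(e')\,\psi_{\beta'}|K_x|.\tag{4.5}$$

*A coupling of four measures.* Let $S=\sum_C|C|^2$, where the sum is over clusters, so that $\chi=N^{-d}\phi_\beta[S]$. By (2.3),
$$\chi'(\beta)=\frac12\sum_{e\ni0}J_k(e)\,\phi_\beta[\rho_e]\,D_e(\beta),\qquad D_e(\beta)=\phi^e_\beta[S]-\phi_\beta[S].\tag{4.6}$$

Fix $e$. We couple configurations $\omega^1,\omega^2,\omega^3,\omega^4$ with laws $\phi_\beta,\phi^e_\beta,\phi_{\beta'},\phi^e_{\beta'}$. Reveal $e$ first. Then explore the cluster $\mathcal K$ of $e$ in $\omega^4$, revealing one at a time all edges that touch it. At each step, use a common uniform variable to sample the edge in each configuration from its conditional law given that configuration's revealed edges. Sample the remaining edges afterwards in the same way.

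By monotonicity, $\omega^1\le\omega^2\le\omega^4$ and $\omega^1\le\omega^3\le\omega^4$. Since $1\le\rho_e\le q$, the formula for $\phi^e$ gives $\mathbb E|\mathcal K|^p\le q2^p\phi_{\beta'}|K|^p$.

When the exploration ends, every edge leaving $\mathcal K$ is closed in all four configurations. Off $\mathcal K$, the configurations $\omega^1$ and $\omega^2$ then have the same conditional law, as do $\omega^3$ and $\omega^4$. Writing $S_{\mathcal K}$ for the contribution to $S$ of the clusters inside $\mathcal K$, we obtain
$$D_e(\beta)=\mathbb E\bigl[S_{\mathcal K}(\omega^2)-S_{\mathcal K}(\omega^1)\bigr],\qquad D_e(\beta')=\mathbb E\bigl[S_{\mathcal K}(\omega^4)-S_{\mathcal K}(\omega^3)\bigr].$$
Both integrands lie in $[0,|\mathcal K|^2]$. In particular, $D_e$ and $\chi'$ are $O(\phi_{\beta'}|K|^2)$ on $[0,\beta']$.

*Discrepancies.* The two integrands agree off the event $\mathcal B$ that some edge touching $\mathcal K$ has $\omega^1\ne\omega^3$ or $\omega^2\ne\omega^4$. Suppose that no such discrepancy has occurred yet, and that the next edge is $e'=\{x,z\}$ with $x\in\mathcal K$. The cluster of $x$ in each configuration is contained in $\mathcal K$. By (4.5), the conditional probability of a discrepancy at $e'$ is therefore at most a constant times $sJ_k(e')$ times the conditional expectation of $|\mathcal K|$.

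The edges touching $\mathcal K$ have total $J_k$-weight at most $|\mathcal K|$. Summing over the steps of the exploration gives $\mathbb P(\mathcal B)\preceq s\,\mathbb E|\mathcal K|^2$. By Cauchy–Schwarz,
$$|D_e(\beta')-D_e(\beta)|\le\mathbb E\bigl[|\mathcal K|^2\mathbb 1_{\mathcal B}\bigr]\preceq s^{1/2}\phi_{\beta'}|K|^4.$$

Together with (4.4) and (4.6), this gives $|\chi'(\beta')-\chi'(\beta)|\preceq s^{1/2}\phi_{\beta'}|K|^4$. The lemma follows because $a'=-\chi'/\chi^2$, $\chi\ge1$, and $(\chi')^2\preceq\phi_{\beta'}|K|^4$ on $[0,\beta']$. ∎

## 5 The case $q<2$: mean-field critical behaviour

In this section we prove Theorem 1.1. Fix $1<q<2$, and put
$$b=\frac{2-q}6,\qquad \kappa_k=\frac b2(1-2^{-k})\le\frac1{12}.$$

### 5.1 Stability of the cubic term

**Proposition 5.1.** *If $\varepsilon$ is sufficiently small, then there are numbers $2=\beta_0>\beta_1>\cdots\ge1/2$, depending on $N$, with*
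$$\beta_k-\beta_{k+1}\asymp2^{-k},\qquad 2^{-k-4}\le a_k(\beta_k)\le2^{-k-1}\beta_k,\tag{5.1}$$
*such that for all $0\le\beta\le\beta_k$, $0\le m\le1$ and integers $p\ge1$,*
$$(b-\kappa_k)m^3\le\Psi_k(\beta,m)-\tfrac12a_k(\beta)m^2\le(\tfrac12+\kappa_k)m^3,\tag{5.2}$$
$$|a_k'(\beta)+1-2^{-k}|\le\kappa_k,\tag{5.3}$$
$$\phi_{k,\beta}|K|^p\preceq_p2^{(2p-1)k}.\tag{5.4}$$

*Proof of Proposition 5.1.* We use induction on $k$. The bound (5.4) is proved afresh at each step, so its constants do not accumulate.

When $k=0$ we have $|K|=1$ and $a_0=1$. By (2.5),
$$1+(2-q)m\le\Psi_0''(m)\le(1-m)^{-1}.$$
Integrating twice gives (5.2), and the other estimates at level $0$ are immediate.

Now suppose that the estimates hold at level $k$. Write $\delta=\delta_k$ and
$$\tilde a(\beta)=a_k(\beta)-2^{-k-1}\beta.$$

*Step 1: the new range of $\beta$.* By (5.3), we have $-3/2\le\tilde a'\le-1/3$ on $[0,\beta_k]$. Also $\tilde a(0)=1$ and $-2^{-k}\le\tilde a(\beta_k)\le0$. We can therefore define $\beta_{k+1}<\beta^+<\beta_k$ by
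$$\tilde a(\beta_{k+1})=2^{-k-4},\qquad \tilde a(\beta^+)=2^{-k-5}.$$
These satisfy $\beta_{k+1}\ge1/2$, $\beta_k-\beta_{k+1}\asymp2^{-k}$ and $\beta^+-\beta_{k+1}\ge2^{-k-6}$.

*Step 2: the potential up to an additive error.* Let $\beta\le\beta^+$ and apply Lemma 3.1 with $j=k+1$. By (5.2), the function $\Psi_k(m)-\frac12\sigma m^2$ is at least
$$P(m)=\tfrac12\tilde am^2+(b-\kappa_k)m^3,$$
which is convex and increasing. Hence $\hat F(0)=0$ and $|F_{k+1}-\hat F|\le\delta$.

We have $\hat F(h)\ge hm-\Psi_k(m)+\frac12\sigma m^2$ for every $h$, and $\hat F(h)\le hm-P(m)$ when $h=P'(m)$. It follows that
$$(b-\kappa_k)m^3-\delta\le\Psi_{k+1}(m)-\tfrac12\tilde am^2\le(\tfrac12+\kappa_k)m^3+\delta.\tag{5.5}$$
We also have $F_{k+1}(h)\le h^2/(2\tilde a)+\delta$.

*Step 3: moments.* Let $X=2^{k+8}$, $\eta=2^{-k-6}$, $n=\lceil C_0(X/\eta)^2\rceil$ and $h_0=1/n\asymp2^{-4k}$. For small $\varepsilon$ we have $\delta\le h_0^2$. Convexity then gives
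$$M_{k+1}(\beta^+,h_0)\le F_{k+1}(\beta^+,2h_0)/h_0\le2^{k+7}h_0.$$
By (2.1), this implies $\phi_{k+1,\beta^+,h_0}[|K|\wedge n]\le X$. Lemma 4.1 now gives
$$\phi_{k+1,\beta,h_0}|K|^p\preceq_p2^{(2p-1)k}\qquad\text{for }\beta\le\beta_{k+1},\tag{5.6}$$
which proves (5.4) at level $k+1$.

*Step 4: removing the additive error.* Let $\beta\le\beta_{k+1}$ and define
$$E(\beta)=a_{k+1}(\beta)-\tilde a(\beta),\qquad G(m)=\frac{\Psi_{k+1}(m)-\frac12a_{k+1}m^2}{m^3}.$$
By (5.6), Lemma 4.2 applies with $R\asymp2^{5k}$. For small $\varepsilon$, its range includes every $m\le\delta^{1/6}=\varepsilon^{1/12}2^{-14k}$. Thus
$$|G(m)|\preceq2^{10k}\quad\text{and}\quad|G(m)-G(\delta^{1/6})|\preceq2^{10k}\delta^{1/6}\qquad\text{for }0<m\le\delta^{1/6}.\tag{5.7}$$
Evaluating (5.5) at $m=\delta^{1/3}$ and using the first bound in (5.7), we find that
$$|E(\beta)|\preceq2^{10k}\delta^{1/3}=\varepsilon^{1/6}2^{-18k}.\tag{5.8}$$
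In particular, $2^{-k-5}\le a_{k+1}(\beta_{k+1})\le2^{-k-3}$, which gives the bounds on $a_{k+1}(\beta_{k+1})$ required in (5.1).

For $m\ge\delta^{1/6}$, (5.5) shows that the distance from $G(m)$ to the interval $[b-\kappa_k,\frac12+\kappa_k]$ is at most
$$\frac\delta{m^3}+\frac{|E|}{2m}\preceq2^{10k}\delta^{1/6}=\varepsilon^{1/12}2^{-4k}.$$
By (5.7), a bound of the same order holds for $m\le\delta^{1/6}$. For small $\varepsilon$ this is less than $\kappa_{k+1}-\kappa_k=b2^{-k-2}$, which proves (5.2) at level $k+1$.

*Step 5: the derivative.* Apply Lemma 4.3 at levels $k$ and $k+1$, using (5.6) and monotonicity in $k$ to bound the fourth moments. This gives
$$|E'(\beta')-E'(\beta)|\preceq2^{7k}|\beta'-\beta|^{1/2}\qquad\text{on }[0,\beta_{k+1}].$$
Each point of this interval lies in a subinterval of length $\ell=\varepsilon^{1/12}2^{-16k}$. Applying the mean value theorem there, we obtain from (5.8) that
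$$|E'(\beta)|\preceq\ell^{-1}\varepsilon^{1/6}2^{-18k}+2^{7k}\ell^{1/2}\preceq\varepsilon^{1/24}2^{-k}.$$
For small $\varepsilon$ this is again less than $\kappa_{k+1}-\kappa_k$. Since $a_{k+1}'=a_k'-2^{-k-1}+E'$, we obtain (5.3) at level $k+1$.

Every smallness condition imposed on $\varepsilon$ was independent of $k$ and $N$, so the induction is complete. ∎

### 5.2 Critical exponents

*Proof of Theorem 1.1.* Let $N\to\infty$ along a sequence on which each $\beta_k$ converges, and call the limits $\bar\beta_k$. By (5.1), these decrease to some $\beta_*\in[1/2,2)$, and $\bar\beta_k-\beta_*\asymp2^{-k}$.

*The density of the infinite cluster.* Let $\beta<\bar\beta_k$ and $j>k$. Since $\hat F(0)\ge0$, Lemma 3.1 and (5.2) give, for large $N$,
$$F_j(\beta,4^{-k})\le\max_{m\ge0}\Bigl[4^{-k}m+2^{-k}m^2-\tfrac b2m^3\Bigr]+\delta_k\preceq8^{-k}.$$
By Lemma 2.2(1),
$$\phi^1_\beta[|K|\wedge4^k]\preceq2^k\qquad\text{for }\beta<\bar\beta_k.\tag{5.9}$$
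Thus $\theta(\beta)\preceq2^{-k}$ for $\beta<\bar\beta_k$, and in particular $\theta(\beta_*)=0$.

For the lower bound, take $\beta=\beta_k$ and $j=k+2$. By (5.1) and (5.2),
$$\Psi_k(m)-\tfrac12\sigma m^2\le-2^{-k-4}m^2+m^3.$$
The minimum of the left side is therefore at most $-2^{-3k-15}$. Since $\Psi_k\ge0$, every minimizer satisfies $m\succeq2^{-k}$. For small $\varepsilon$, Lemma 3.2 gives $M_i(\beta_k,h)\ge c2^{-k}-\delta_{i-1}/h$ for all $i>k+2$ and $h>0$.

Monotonicity and Lemma 2.2(4) now show that $\theta(\beta)\succeq2^{-k}$ for $\beta>\bar\beta_k$. Hence $\beta_c=\beta_*$, $\theta(\beta_c)=0$, and $\theta(\beta_c+t)\asymp t$.

*The critical volume tail.* By (5.1) and (5.3), for $k\ge1$, $0\le t\le\beta_c$ and large $N$,
$$a_k(\beta_c-t)\asymp2^{-k}+t.\tag{5.10}$$
If $2^{-k}\ge t/4$, then $\phi_{k,\beta_c-t}|K|\succeq2^k$, while $\phi_{k,\beta_c-t}|K|^2\preceq8^k$ by (5.4). Using $|K|\wedge n\ge|K|-|K|^2/n$ and Lemma 2.2(2), we obtain
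$$\phi^1_{\beta_c-t}\bigl[|K|\wedge C4^k\bigr]\succeq2^k\tag{5.11}$$
for a sufficiently large constant $C$.

At $t=0$, (5.9) and (5.11) give $\phi^1_{\beta_c}[|K|\wedge n]\asymp\sqrt n$. Markov's inequality gives the upper bound on the tail. For the lower bound, take a sufficiently large constant $\lambda$ and note that
$$\lambda n\,\phi^1_{\beta_c}(|K|\ge n)\ge\phi^1_{\beta_c}[|K|\wedge\lambda n]-\phi^1_{\beta_c}[|K|\wedge n]\ge\sqrt n.$$

*Subcritical moments.* Let $0<t\le\beta_c$. By (5.10), we have $\phi_{k,\beta_c-t/2}|K|\preceq1/t$ for every $k\ge1$ and large $N$. Lemma 4.1 with $h=0$ and $\eta=t/2$ gives $\phi_{k,\beta_c-t}|K|^p\preceq_pt^{1-2p}$. The upper bound follows from Lemma 2.2(3), since the free and wired measures agree at $\beta_c-t$.

For the lower bound, (5.11) gives $\chi:=\phi^1_{\beta_c-t}|K|\succeq1/t$. Since $\phi^1_{\beta_c-t}[|K|\wedge n]\preceq\sqrt n$, at least half of $\chi$ comes from clusters of size at least $c\chi^2$. Hence $\phi^1_{\beta_c-t}|K|^p\succeq_p\chi^{2p-1}\succeq_pt^{1-2p}$. ∎

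## 6 The case $q>2$: discontinuity

In this section we prove Theorem 1.2. Fix $q>2$. By (2.5), we have $\Psi_0''(m)<1$ for small $m>0$. We can therefore choose $\beta^\circ\in(1/q,1)$ and $j_0\ge1$, depending only on $q$, such that
$$\min_{0\le m\le1}\Bigl[\Psi_0(m)-\tfrac12\beta^\circ(1-2^{-j_0})m^2\Bigr]<0.\tag{6.1}$$
Put
$$\gamma=\frac{1-\beta^\circ}4,\qquad \mu_k=\frac\gamma{2q}(1+2^{-k}),\qquad c_k=\gamma+(1-2\gamma)2^{-k}.$$
The next proposition says that, for $\beta$ up to $\beta^\circ$, a small magnetization is at most linear in the field.

**Proposition 6.1.** *There exists $\tau>0$ such that, if $\varepsilon$ is sufficiently small, then*
$$M_k(\beta,h+\tau4^{-k})\le\mu_k\quad\Longrightarrow\quad c_kM_k(\beta,h)\le h$$
*for all $k\ge0$, $h\ge0$ and $1/(2q)\le\beta\le\beta^\circ+\gamma2^{-k}$.*

*Proof of Proposition 6.1.* For $k=0$, the hypothesis gives $f'\le1+\gamma$ on $[0,h]$, so that $(1-\gamma)f(h)\le h$.

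Assume the claim at level $k$. Write $r=\tau4^{-k-1}$, $\eta=\tau^28^{-k}$ and $\delta=\delta_k$. We first choose $\tau$ small, and then choose $\varepsilon$ small in terms of $\tau$. Suppose that $\beta$ lies in the range for level $k+1$ and that $M_{k+1}(\beta,h+r)\le\mu_{k+1}$.

Let $\beta'\in\{\beta,\beta+\eta\}$, and form $\hat F$ at $\beta'$ with $j=k+1$. Given $0\le t\le h+r/2$, let $m$ maximize $F_k(\beta',t+\sigma m)-\frac12\sigma m^2$. Then $m=M_k(\beta',t+\sigma m)$. By convexity of $F_k$, it follows that $m$ is a subgradient of $\hat F$ at $t$. Lemma 3.1 and the bound $|\partial_\beta F_{k+1}|\le1/2$ give
$$m\le\frac2r\Bigl[F_{k+1}(\beta,t+r/2)-F_{k+1}(\beta,t)+\eta+2\delta\Bigr]\le\mu_{k+1}+O(\tau2^{-k}).$$

Maximality of $m$ also implies that
$$F_k(\beta',t+\sigma m+z)-F_k(\beta',t+\sigma m)\le zm+\frac{z^2}{2\sigma}\qquad\text{for }z\ge0.$$
Taking $z=8r$ and using convexity, we obtain for small $\tau$ that
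$$M_k(\beta',t+\sigma m+4r)\le m+8r/\sigma\le\mu_{k+1}+O(\tau2^{-k})\le\mu_k.$$
The induction hypothesis therefore gives $c_km\le t+\sigma m$. Since $\sigma\le(1-3\gamma)2^{-k-1}$, we have
$$m\le t/c',\qquad\text{where }c'=c_{k+1}+\gamma2^{-k-1}.$$

This bounds the slope of $\hat F$. Taking a difference quotient of $F_{k+1}$ over an interval of length $\delta^{1/2}$ and using Lemma 3.1 again, we deduce that
$$\frac{M_{k+1}(\beta',t)}t\le\frac1{c'}+O(\delta^{1/4})\qquad\text{for }\delta^{1/4}\le t\le h+r/4.\tag{6.2}$$
Since $1/c_{k+1}-1/c'\ge\gamma2^{-k-1}$, this proves the claim when $h\ge\delta^{1/4}$.

The case $h=0$ is trivial, so suppose that $0<h<\delta^{1/4}$. Let $n=\lceil C\eta^{-2}\rceil$ for a large constant $C$. Then $\delta^{1/4}\le1/n\le r/4$ for small $\varepsilon$. By (6.2) and (2.1),
$$\phi_{k+1,\beta+\eta,1/n}[|K|\wedge n]\le4/\gamma.$$
Lemma 4.1 gives $\phi_{k+1,\beta,1/n}|K|^3\preceq\eta^{-2}$. By (4.2) and (6.2),
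$$\frac{M_{k+1}(\beta,h)}h\le\frac{M_{k+1}(\beta,\delta^{1/4})}{\delta^{1/4}}+O(\eta^{-2}\delta^{1/4})\le\frac1{c'}+O\bigl(\tau^{-4}\varepsilon^{1/8}2^{-15k}\bigr).$$
This is at most $1/c_{k+1}$ for small $\varepsilon$, which completes the induction. ∎

*Proof of Theorem 1.2.* By (6.1), we can apply Lemma 3.2 at $\beta^\circ$ with $k=0$, $j=j_0$ and a positive minimizer $m$ depending only on $q$. For small $\varepsilon$, Lemma 2.2(4) then gives $\theta(\beta^\circ)>0$. Hence $1/q\le\beta_c\le\beta^\circ$.

Now suppose that $1/(2q)\le\beta\le\beta^\circ$ and $\theta(\beta)<\gamma/(2q)$. By Lemma 2.2(4), there is $h_0>0$ such that $M_k(\beta,2h_0)\le\mu_k$ for every $k$ and all large $N$. Once $\tau4^{-k}\le h_0$, Proposition 6.1 gives $F_k(\beta,h)\le h^2/(2\gamma)$ for all $h\le h_0$. Letting $n\to\infty$ in Lemma 2.2(1), we obtain $\phi^1_\beta|K|\preceq1$, and in particular $\theta(\beta)=0$.

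This proves that the susceptibility is bounded on $[0,\beta_c)$. It also shows that $\theta$ takes no value in $(0,\gamma/(2q))$ on $[\beta_c,\beta^\circ]$. Since $\theta(\beta^\circ)>0$ and $\theta$ is right-continuous, we conclude that $\theta(\beta_c)\ge\gamma/(2q)$. ∎
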